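\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\kk}{\mathbf k}
\newcommand{\B}{\mathfrak B}
\newcommand{\Gm}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\car}{char}

\begin{document}
\title{Pointed Hopf algebras of dimension $2^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

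\begin{abstract}
Let $\kk$ be an algebraically closed field with $\car\kk\ne2$. For every $n$ we classify the pointed Hopf algebras of dimension $2^n$ over $\kk$ up to cocycle deformation. Each is a cocycle deformation of the bosonization of a Nichols algebra, and the resulting finite list does not depend on $\kk$. The same holds whenever the group of group-likes is nilpotent and the dimension is nonzero in $\kk$. For $2^n\le128$ we also determine the isomorphism classes. The number of parameters needed in dimension $2^n$ is asymptotic to $n^2/2$.
\end{abstract}
\maketitle

\section{Introduction}

Gra\~na \cite{G} classified the pointed Hopf algebras of dimension $32$ in every characteristic different from $2$, and found infinite families among them. Masuoka \cite{Ma} observed that the first known infinite families of Hopf algebras become finite when one works up to cocycle deformation.

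Later progress has been mostly in characteristic $0$. There, a finite dimensional pointed Hopf algebra with abelian group is generated by group-likes and skew-primitives \cite{AS,A}, and is a cocycle deformation of its associated graded algebra \cite{AG}. The same is known in odd dimension \cite{AHV} and for the standard non abelian braidings treated in \cite{ALS}. A proof of the generation statement for all groups in characteristic $0$ is proposed in \cite{Z}; we do not use it.

In positive characteristic the closest result is due to Xiong \cite{X}. For dimension prime to the characteristic, it gives generation when the group has odd order, and the cocycle statement when the group is moreover abelian. Both hold outside a finite set of characteristics that depends on the group. Here no characteristic prime to the dimension is excluded, and the group can be any nilpotent group.

For a Yetter--Drinfeld module $V$ over a group $\Gm$, let $\Lambda(V)$ be the space of $\Gm$-invariant linear forms on the minimal relations of the Nichols algebra $\B(V)$ which vanish on the relations of degree $1\in\Gm$. We prove the following.

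\begin{thm}\label{main}
Let $\kk$ be an algebraically closed field and $m$ a positive integer which is nonzero in $\kk$. Consider the pointed Hopf algebras $A$ of dimension $m$ such that $\Gm=G(A)$ is nilpotent. (If $m$ is a prime power, these are all the pointed Hopf algebras of dimension $m$.)
\begin{enumerate}
\item For each $A$ we have $\gr A\simeq\B(V)\#\kk\Gm$, and $A$ is a cocycle deformation of $\gr A$.
\item The classes under cocycle deformation correspond bijectively to the pairs $(\Gm,V)$ with $\Gm$ nilpotent and $|\Gm|\dim\B(V)=m$, up to isomorphism and twisting by $2$-cocycles of $\Gm$. This set is finite, and it is the same over $\kk$ as over $\CC$.
\end{enumerate}
Suppose now that $m=2^n$.
\begin{enumerate}\setcounter{enumi}{2}
\item If $n\le7$, the isomorphism classes correspond bijectively to the isomorphism classes of triples $(\Gm,V,\lambda)$ with $|\Gm|\dim\B(V)=2^n$ and $\lambda\in\Lambda(V)$. For arbitrary $n$ the same holds for the algebras with $|\Gm|\ge2^{n-5}$.
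\item Let $e(n)$ be the largest dimension of an algebraic family of these algebras in which every isomorphism class occurs finitely many times. For $n\ge5$,
$$\binom{n-\lceil\log_2n\rceil-2}{2}\le e(n)\le\binom n2 .$$
\end{enumerate}
\end{thm}

The pairs in (2) are read off from the lists in \cite{H,HV1,HV2}. The case $n=5$ of (3) is the classification of \cite{G} in a uniform form; see Remark \ref{d4} for a correction to that list. We do not prove (3) for all $n$: for $n\ge8$ our classification is complete only up to cocycle deformation.

\subsection{Notation and conventions}
From now on $\Gm$ is a finite nilpotent group whose order is nonzero in $\kk$. We often use that a nilpotent group generated by one conjugacy class is cyclic. Yetter--Drinfeld modules over $\kk\Gm$ are called YD-modules. They form a semisimple category with braiding $c$, and $\Hom_{YD}$ denotes morphisms in it.

The \emph{twist} of a YD-module $V=\oplus_gV_g$ is the automorphism $\theta(v)=g\cdot v$, $v\in V_g$. It is a scalar on each simple module. The group $\Aut(\Gm,V)$ consists of the pairs $(f,u)\in\Aut\Gm\times GL(V)$ with $u(V_g)=V_{f(g)}$ and $u(g\cdot v)=f(g)\cdot u(v)$. We put
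$$\Tor_a(V)=\Tor_a^{\B(V)}(\kk,\kk).$$
Thus $\Tor_1(V)=V$, and $\Tor_2(V)$ is the YD-module of minimal relations.

We call $V$ \emph{admissible} if $\dim\B(V)$ is finite and nonzero in $\kk$. Duals of admissible modules are admissible, and so are submodules, by the Nichols--Zoeller theorem. The same theorem shows that \emph{the twist of an admissible module has no eigenvalue $1$}: a homogeneous fixed vector would generate a Nichols algebra of dimension $\car\kk$ or $\infty$.

We write $V=\oplus_{i\in I}V_i$, with $V_i$ simple of twist $q_i$, and $V_J=\oplus_{j\in J}V_j$. Everything is graded by $\ZZ^I$, with $\deg V_i=\al_i$ and $\deg V_i^*=-\al_i$. The sum of the coordinates of $\nu\in\ZZ^I$ is its \emph{total degree} $|\nu|$, and $\rho(\nu)=\prod_iq_i^{\nu_i}$.

\subsection{The method}
We follow the lifting procedure, but we do not present the Nichols algebras by generators and relations. Instead we show that the third cohomology of the Drinfeld double of $\B(V)\#\kk\Gm$ vanishes in nonzero degrees. This cohomology is invariant under reflections of $V$. Reflecting, we move any given class to a position where it involves only a relation of rank one or of Serre type, and there we can exclude it. The lifting step and the generation step both follow from this vanishing.

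\subsection{Contents}
Section \ref{nich} collects what we need on Nichols algebras, and Section \ref{coh} proves the vanishing theorem. Parts (1) and (2) of Theorem \ref{main} are proved in Section \ref{nilp}, part (3) in Section \ref{small}, and part (4) in Section \ref{par}.

\section{The Nichols algebras that occur}\label{nich}

We use the following facts on a finite dimensional $\B(V)$. They hold in every characteristic; see \cite{AHS} and \cite[Chs.~12--15]{HS}.

\begin{itemize}
\item[(R1)] For $i\in I$ we have $\B(V)=K\#\B(V_i)$, with $K$ a graded Hopf algebra in the Yetter--Drinfeld category of $\B(V_i)\#\kk\Gm$. It is generated by the $\B(V_i)$-modules $L_j=\oplus_{s=0}^{m_{ij}}L_j(s)$, $j\ne i$, where $L_j(s)=(\ad V_i)^sV_j\ne0$.
\item[(R2)] The \emph{reflection} of $V$ at $i$ has the simple summands $V_i^*$ and $L_j(m_{ij})$. Their degrees $-\al_i$ and $\al_j+m_{ij}\al_i$ form a new basis of $\ZZ^I$, the new simple roots. Reflection preserves $\dim\B(V)$ and the subgroup generated by $\supp V$.
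\item[(R3)] For $J\subseteq I$ there is a sequence of reflections at indices in $J$ that carries the set $\{\al_j\}_{j\in J}$ to $\{-\al_j\}_{j\in J}$, and in which each root at which one reflects lies in the original cone $\NN^J$.
\item[(R4)] For $J=I$ these roots are the positive roots $\beta$. If $V_\beta$ are the corresponding summands, then $\B(V)$ is an iterated smash product of the $\B(V_\beta)$, up to passing to opposite algebras.
\end{itemize}

By (R1), $\Tor_2(V)_{a\al_i+\al_j}$ is the space of minimal relations of degree $a$ of the module $L_j$, viewed as a quotient of $\B(V_i)\otimes V_j$. The next lemma is well known; cf.\ \cite[\S2]{X}.

\begin{lem}\label{twist}
The twist of $\Tor_2(V)_\nu$ is $\rho(\nu)$.
\end{lem}
\begin{proof}
On $T(V)$, both $\theta$ and the square of the antipode $S$ are multiplicative up to $c^2$. Hence $\theta S^{-2}$ is an algebra map, and it equals $\rho(\nu)$ in degree $\nu$. A relation is primitive modulo the relations of lower degree, so $S^2$ fixes its class.
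\end{proof}

Write $V_i\perp V_j$ if $c^2=\id$ on $V_i\otimes V_j$. The \emph{components} of $V$ are the sums over the connected components of the graph in which $i$ and $j$ are joined when $V_i\not\perp V_j$. The algebra $\B(V)$ is the braided tensor product of the Nichols algebras of the components.

\begin{prop}[Heckenberger--Vendramin]\label{hv}
Let $V$ be admissible and let $\supp V$ generate $\Gm$. If $\dim V_i>1$, then $q_i=-1$ and the homogeneous components of $V_i$ are lines. If $i\ne j$, $V_i\not\perp V_j$, and these two modules are not both lines, then up to order one of the following holds.
\begin{itemize}
\item[(a)] The dimensions are $2,1$. The braiding of $V_i\oplus V_j$ is of Cartan type $A_3$ at $-1$, and the line is the middle vertex.
\item[(b)] The dimensions are $2,2$. No element of one support commutes with an element of the other, $m_{ij}=m_{ji}=1$, and $(\ad V_i)V_j$ and $(\ad V_j)V_i$ have dimension $2$.
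\item[(c)] The supports are $\{\epsilon^kg\}_{k\in\ZZ/4}$ and $\{h,\epsilon^{-1}h\}$, where $\epsilon$ has order $4$ and
$$hg=\epsilon gh,\qquad g\epsilon=\epsilon^{-1}g,\qquad h\epsilon=\epsilon h.$$
The nonzero spaces $(\ad V_i)^sV_j$ have dimensions $2,4,2$, and the nonzero spaces $(\ad V_j)^sV_i$ have dimensions $4,4$.
\end{itemize}
\end{prop}
\begin{proof}
If $V_i\perp V_j$, then each element of $\supp V_i$ acts by a scalar on each homogeneous component of $V_j$. So every summand stays simple over the group generated by the support of its component. If that group is abelian, the summands are lines.

Otherwise the component has at least two summands, and it appears in \cite[Thm.~2.1]{HV1} or \cite[Thm.~2.5]{HV2}, which hold in every characteristic. The examples involving the groups called there $\Gamma_3$ and $T$ are not nilpotent. The examples special to characteristic $3$ are not admissible. What remains are the $64$-dimensional example over $\Gamma_2$, the example over $\Gamma_4$, and the types $\alpha,\gamma,\delta,\varepsilon,\varphi$. The example over $\Gamma_4$ is (c), and the other ones contain only pairs as in (a) and (b), or pairs of lines.
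\end{proof}

Fix an identification of the $|\Gm|$-th roots of unity in $\kk$ and in $\CC$. Through the characters of the centralizers it gives a bijection $V\mapsto V_\CC$ between the isomorphism classes of YD-modules over the two fields.

\begin{lem}\label{transfer}
If $r$ is nonzero in $\kk$, then $\dim\B(V)=r$ if and only if $\dim\B(V_\CC)=r$.
\end{lem}
\begin{proof}
The bijection respects restriction, tensor products and twists, and therefore components. So we may assume that $V$ has one component and that $\supp V$ generates $\Gm$.

Let $\Gm$ be abelian, and suppose that the dimension is $r$ over one of the fields. Then $q_{ii}\ne1$ for all the iterated reflections of the braiding matrix. The integers
$$m_{ij}=\min\{s:(s+1)_{q_{ii}}(1-q_{ii}^sq_{ij}q_{ji})=0\}$$
thus depend only on multiplicative relations among roots of unity, and so do the reflected matrices. Hence the Weyl groupoid is the same finite one over both fields. Both dimensions are the product of the orders of the twists of the $V_\beta$.

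If $\Gm$ is not abelian, we are left with the examples named in the previous proof, and $\car\kk\ne2$. In all characteristics $\ne2$ they are defined by the same equations among character values and have the same dimensions \cite{HV1,HV2}.
\end{proof}

\begin{lem}\label{serre}
Let $V$ be admissible, let $\supp V$ generate $\Gm$, and let $i\ne j$. If $\Tor_2(V)_{a\al_i+\al_j}\ne0$, then $q_i^a\ne1$.
\end{lem}
\begin{proof}
Suppose first that $V_i=\kk x$. Let $N$ be the order of $q=q_i$, and let $\tilde q$ be the scalar by which $c^2$ acts on $V_i\otimes V_j$. Then $L_j=\kk[x]/(x^d)\otimes V_j$, where
\begin{equation}\label{string}
d=\min\{s\ge1:(s)_q(1-q^{s-1}\tilde q)=0\}.
\end{equation}
There is a relation only if $d<N$, and then $a=d$.

Now let $\dim V_i>1$, so that $q_i=-1$. We must show that $a$ is odd. If $V_i\perp V_j$, then $L_j=V_j$ and $a=1$. In case (a) the module $L_j$ is free. In the other cases let $\tilde L$ be the quotient of $\B(V_i)\otimes V_j$ by the relations of degree one. For nonzero homogeneous $v\in V_i$ and $y\in V_j$ we have $(\ad v)y\ne0$, since their degrees do not commute.

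Let $V_i$ have a homogeneous basis $v,v'$. Since $\dim L_j(1)=\dim V_j$, we get $\tilde L(1)=vV_j=v'V_j$. As $v^2=v'^2=0$, it follows that $\tilde L(2)=0$. Thus $a=1$.

It remains to treat (c) with $\dim V_i=4$. Here $a\le3$ because $L_j(3)=0$, and we must exclude $a=2$. Take $y_k\in V_i$ of degree $\epsilon^kg$, and $v,v'\in V_j$ of degrees $h,\epsilon^{-1}h$. Write $\sim$ for equality up to a nonzero scalar. In $\B(V_i)$ we have $y_k^2=0$. Also $y_ky_{k+2}\sim y_{k+2}y_k$, because $\epsilon^2$ acts on $V_i$ by a sign. Comparing degrees in $\tilde L(1)$ gives $y_kv\sim y_{k-1}v'$. Hence $\tilde L(2)$ is spanned by the $y_ly_kv$, and these vanish for $l=k,k-1$.

So $\tilde L(2)$ lives in the two conjugate degrees $\epsilon^2g^2h$ and $\epsilon g^2h$. The first component is spanned by $e_0=y_2y_0v$ and $e_1=y_3y_1v$. Since $h\cdot y_k\sim y_{k+1}$, we have $\theta(e_0)\sim e_1$. On the other hand $\theta=-1$ on $\tilde L(2)$. Indeed, this holds on $\Tor_2(V)_{2\al_i+\al_j}$ by Lemma \ref{twist}, and on $L_j(2)$ by Proposition \ref{hv} applied to the reflection of $V$. Therefore $e_0\sim e_1$, so $\dim\tilde L(2)\le2$ and $\tilde L(2)=L_j(2)$.
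\end{proof}

In characteristic $0$ the next statement is known by inspection of Heckenberger's list \cite{A,AKM}. We give a proof that needs no list.

\begin{lem}\label{sign}
Let $\Gm$ be abelian, $V$ admissible and $i\ne j$. Then $\Tor_2(V)_{a\al_i+\al_j}$ is not isomorphic to any $V_l$.
\end{lem}
\begin{proof}
By \eqref{string} and Lemma \ref{transfer} we may take $\kk=\CC$. Let $\chi$ be the bicharacter of $\ZZ^I$ given by the braiding matrix, and put $b(\beta,\gamma)=\chi(\beta,\gamma)\chi(\gamma,\beta)$. The Hilbert series of $\B(V)$ is $\prod(1-\zeta t^\beta)$. Here $\beta$ runs over the positive roots, and $\zeta$ over the powers of $\chi(\beta,\beta)$ other than $1$. For $\eta\in\ZZ^I$ define the character $z_\eta=\rho^{-1}b(\eta,\cdot)$, and put
$$s(\eta)=\rho(\eta)\prod_{\zeta z_\eta(\beta)\ne1}\bigl(1-\zeta z_\eta(\beta)\bigr)\ \in\ \CC^\times/\mathbb R_{>0}.$$

\emph{Claim.} Let $i$ be any index and $N$ the order of $q=q_i$. If $0<a<N$ and $q^{a-1}b(\eta,\al_i)=1$, then $\eta'=\eta+a\al_i$ satisfies $s(\eta')=-s(\eta)$.

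We have $z_\eta(\al_i)=q^{-a}$ and $z_{\eta'}(\al_i)=q^a$. So the root $\al_i$ contributes $N/(1-q^{-a})$ to $s(\eta)$ and $N/(1-q^a)$ to $s(\eta')$. Together with $\rho(\eta')=q^a\rho(\eta)$, this gives the ratio $-1$. We show that the other roots contribute a positive ratio.

Take $K$ as in (R1). The degrees of a composition factor of $K$ form a string $\gamma,\gamma+\al_i,\dots,\gamma+(d-1)\al_i$. As in \eqref{string}, either $d=N$ or $q^{d-1}b(\gamma,\al_i)=1$. The sums of $z_\eta$ and of $z_{\eta'}$ over the string are
$$z_\eta(\gamma)\sum_{r<d}q^{-ar}\qquad\text{and}\qquad z_\eta(\gamma)\,b(\gamma,\al_i)^a\sum_{r<d}q^{ar}.$$
They are equal in both cases. Put $\omega(\gamma)=\sum_{k\ne i}\gamma_k$, which is constant on strings. Summing over the composition factors we obtain the polynomial identity
$$\prod_{\beta\ne\al_i,\ \zeta}\bigl(1-\zeta z_\eta(\beta)u^{\omega(\beta)}\bigr)=\prod_{\beta\ne\al_i,\ \zeta}\bigl(1-\zeta z_{\eta'}(\beta)u^{\omega(\beta)}\bigr).$$
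Let the real number $u$ tend to $1$ from below. The factors that tend to $0$ are positive, since $\omega(\beta)>0$. So the products of the remaining factors have the same argument in the limit. This proves the claim.

Let $\nu=a\al_i+\al_j$ be the degree of a relation. The claim with $\eta=0$ gives $s(\al_k)=-s(0)$ for all $k$. With $\eta=\al_j$ it gives $s(\nu)=s(0)$. If the relation were isomorphic to $V_l$, then $z_\nu=z_{\al_l}$, and $\rho(\nu)=\rho(\al_l)$ by Lemma \ref{twist}. This would give $s(\nu)=s(\al_l)$, a contradiction.
\end{proof}

\section{The cohomology of the double}\label{coh}

Let $V$ be admissible, let $D$ be the Drinfeld double of $\B(V)\#\kk\Gm$, and put $\HH^n(V)=\Ext^n_D(\kk,\kk)$. This space is graded by $\ZZ^I$, where $\HH^n(V)_\mu$ is the graded $\Ext$ from the trivial module in degree $0$ to the trivial module in degree $\mu$. Put
$$E^n(V)_\mu=\bigoplus_{a+b=n}\Hom_{YD}\bigl((\Tor_a(V)\otimes\Tor_b(V^*))_\mu,\kk\bigr).$$
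For $J\subseteq I$, the space $E^n(V_J)_\mu$ is a direct summand of $E^n(V)_\mu$.

\begin{lem}\label{tools}
\begin{enumerate}
\item $\HH^n(V)_\mu$ is a subquotient of $E^n(V)_\mu$.
\item If $E^3(V)_\mu=E^3(V_J)_\mu$, then $\HH^3(V)_\mu$ embeds in $\HH^3(V_J)_\mu$.
\item $\HH^n(V)$ embeds, preserving total degrees, in the same space computed over the subgroup $\Gm'$ generated by $\supp V$.
\item $\HH^n(V)_\mu$ does not change under reflections, when the new summands are given the degrees in (R2).
\end{enumerate}
\end{lem}
\begin{proof}
The double has a triangular decomposition $\B(V)\otimes D(\kk\Gm)\otimes\B(V^*)$, in which the braided commutators of $V$ with $V^*$ lie in $D(\kk\Gm)$. The last factor is formed with the inverse braiding, which gives the same algebra. Filter $D$ by giving $V$ and $V^*$ degree one. Then $\gr D$ is the smash product of the braided tensor product $\B(V)\otimes\B(V^*)$ with the semisimple algebra $D(\kk\Gm)$. By the K\"unneth formula, $\Ext_{\gr D}^n(\kk,\kk)=E^n(V)$. This gives (1).

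The double $D_J$ attached to $V_J$ is a subalgebra of $D$, and $\gr D_J$ is a retract of $\gr D$. Let $C$ be the kernel of the restriction of bar cochains from $D$ to $D_J$. Then $H^n(\gr C)$ is the kernel of $E^n(V)\to E^n(V_J)$. Under the hypothesis of (2) we get $H^3(C)_\mu=0$, which proves (2).

The characteristic function $e\in D(\kk\Gm)$ of the normal subgroup $\Gm'$ is a central idempotent of $D$, and it acts as $1$ on $\kk$. The algebra $De$ is a crossed product of the double attached to $\Gm'$ with $\Gm/\Gm'$. So $\HH^n(V)$ is the space of $\Gm/\Gm'$-invariants in the cohomology over $\Gm'$. This gives (3).

Finally, by (R1), graded $D$-modules are Yetter--Drinfeld modules over $K$ in the category of graded Yetter--Drinfeld modules over $\B(V_i)\#\kk\Gm$. The latter category is braided equivalent to the one for $V_i^*$, by a functor that preserves underlying graded spaces. This functor carries $K$ to the corresponding algebra for the reflection of $V$; see \cite[Chs.~12--13]{HS} and \cite{BLS}. The resulting equivalence fixes the trivial module in each degree, and (4) follows.
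\end{proof}

\begin{thm}\label{van}
If $V$ is admissible, then $\HH^3(V)$ vanishes in every nonzero total degree.
\end{thm}
\begin{proof}
We argue by induction on $\dim\B(V)$, for all groups at once; the case $V=0$ is clear. By Lemma \ref{tools}(3) we may assume that $\supp V$ generates $\Gm$. Suppose that $\HH^3(V)_\mu\ne0$ with $\mu\ne0$. We may replace $V$ by any iterated reflection, writing $\mu$ in the new simple roots. A reflection at $i$ changes only the $i$-th coordinate of $\mu$.

At every stage $E^3(V)_\mu\ne0$. By Lemma \ref{tools}(2) and induction, at every stage we also have:
\begin{equation}\label{min}
\text{if }|\mu|\ne0\text{ and }E^3(V)_\mu=E^3(V_J)_\mu,\text{ then }J=I.
\end{equation}

\emph{Step 1: $\mu$ is never a multiple of a simple root.} Suppose $\mu=a\al_i$. Reflecting if necessary, $a>0$. The summands of $E^3(V)_\mu$ that are not in $E^3(V_i)_\mu$ are the spaces $\Hom_{YD}(\Tor_2(V)_{a\al_i+\al_j},V_j)$ with $j\ne i$. They vanish by Lemmas \ref{twist} and \ref{serre}, because $q_i^aq_j\ne q_j$. By \eqref{min}, $V=V_i$. Thus $\Gm$ is cyclic and $V$ is a line, of degree $g$ say. If $N$ is the order of $q_i$, then $g$ acts on $\Tor_3(V)$ by $q_i^{N+1}$ and on $\Tor_2(V)\otimes V^*$ by $q_i^{N-1}$. Hence $E^3(V)_\mu=0$, a contradiction.

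\emph{Step 2: we may assume that $\mu$ has coordinates of both signs.} By Step 1, each reflection leaves some nonzero coordinate unchanged. The sequence in (R3) for $J=I$ exchanges the positive and negative cones. So at some stage $\mu$ lies in neither cone.

For such $\mu$, the condition $E^3(V)_\mu\ne0$ forces
\begin{equation}\label{mixed}
\pm\mu=\nu-\al_l,\qquad \nu\in\NN^J,\quad J=I\setminus\{l\},\quad|\nu|\ge2.
\end{equation}
We treat the sign $+$. For the sign $-$, apply Step 3 to $-\mu$ and use the dual modules in Step 4.

\emph{Step 3: we may assume that $\nu=a\al_i$ or $\nu=a\al_i+\al_j$.} Follow the sequence in (R3) for $J$. The $l$-th coordinate of $\mu$ stays equal to $-1$. At the end the $l$-th simple root is $\al_l+\gamma$, with $\gamma$ in the original cone $\NN^J$. The $J$-part of $\mu$ is then $\nu+\gamma$, whose new coordinates are all $\le0$.

So there is a first reflection, at $i$ say, after which the $J$-part of $\mu$ fails to be nonnegative of total degree $\ge2$. Let $d$ be the sum of its coordinates outside $i$. If $d\ge2$, the new $i$-th coordinate must be negative. Then the positive coordinates of $\mu$ add up to at least $2$ and the negative ones to at most $-2$, against \eqref{mixed}. Hence $d\le1$, and we stop just before this reflection.

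\emph{Step 4.} Now $E^3(V)_\mu=\Hom_{YD}(\Tor_2(V)_\nu,V_l)\ne0$. In particular $q_l=\rho(\nu)$. By \eqref{min}, $I$ consists of $l$ and the indices occurring in $\nu$. The supports of the summands occurring in $\nu$ generate a subgroup containing $\supp V_l$, so they generate $\Gm$.

If $\nu=a\al_i$, then $\Gm$ is cyclic, $V_i$ is a line, and $a$ is the order of $q_i$. So $q_l=1$, which is impossible.

Let $\nu=a\al_i+\al_j$. By Lemma \ref{sign}, $\Gm$ is not abelian. Then neither $V_i$ nor $V_j$ is a line, since otherwise $\Gm/Z(\Gm)$ would be cyclic. Thus $q_i=q_j=-1$, and $a$ is odd by Lemma \ref{serre}. Again $q_l=1$, a contradiction.
\end{proof}

\section{$\Gm$ nilpotent}\label{nilp}

\subsection{The liftings}
Let $H=\B(V)\#\kk\Gm$ with $V$ admissible, graded by total degree. Consider the full Gerstenhaber--Schack double complex \cite{GS}
$$C^{a,b}=\Hom(H^{\otimes a},H^{\otimes b}),\qquad a,b\ge0.$$
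Its total cohomology is $\Ext(H,H)$ in the category of Hopf bimodules \cite{T}, which is $\HH(V)$. As usual we may restrict to cochains normalized with respect to the unit and the counit. The next proof is the standard order by order argument, which goes back to Gerstenhaber and Drinfeld.

\begin{prop}\label{def}
Let $A$ be a Hopf algebra with a finite Hopf filtration and $\gr A\simeq H$.
\begin{enumerate}
\item If the filtration is ascending, then $A\simeq H^\sigma$ for a $2$-cocycle $\sigma$ which is trivial on $\Gm\times\Gm$.
\item Suppose that $A$ has a Hopf algebra grading by nonnegative \emph{weights}, compatible with the filtration, and that the part of weight $0$ of $H$ is $\kk\Gm$. Then $A\simeq H$ by a weight preserving isomorphism, whether the filtration is ascending or descending.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Split the filtration so as to identify $A$ with $H$ as vector spaces, with the same unit and counit. More generally, consider a coquasi-bialgebra structure $(\Phi,m,\Delta)$ on $H$, with associator $\Phi$, that differs from the structure of $H$ by maps lowering the degree by at least $d\ge1$. Up to signs, the parts that lower it by exactly $d$ form a cocycle
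$$(\Phi_d,m_d,\Delta_d,0)\in C^{3,0}\oplus C^{2,1}\oplus C^{1,2}\oplus C^{0,3}.$$
The cocycle equations are the linearizations of the pentagon, of quasi-associativity, of the multiplicativity of $\Delta$ and of coassociativity.

By Theorem \ref{van}, this cocycle is the coboundary of some $(\tau,f,j)\in C^{2,0}\oplus C^{1,1}\oplus C^{0,2}$ that lowers the degree by $d$. Since $H\otimes H$ has no negative degrees, $j=0$. Twist the multiplication by $\varepsilon\otimes\varepsilon\pm\tau$ and transport the structure along $\id\pm f$. With suitable signs, this removes the terms of order $d$.

Starting from $A$, we reach $H$ after finitely many steps. So $H$ is isomorphic to a twist of $A$. Both associators are trivial, so the twisting form is a $2$-cocycle. It is trivial in degree $0$ by construction.

(2) Choose the splitting and all cochains of weight $0$. An element of weight $0$ in $C^{a,0}$ or $C^{0,b}$ has degree $0$. So $\tau=j=0$ at each step, whether the degree is lowered or raised, and only the maps $\id\pm f$ are used.
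\end{proof}

\subsection{There are no other diagrams}
Degenerating braided Hopf algebras to Nichols algebras is also the idea of Meir's approach \cite{Me}.

\begin{prop}\label{gen}
Let $R$ be a connected graded Hopf algebra in the category of YD-modules, whose dimension is finite and nonzero in $\kk$. If $\PP(R)=R(1)$, or if $R(1)$ generates $R$, then $R$ is a Nichols algebra.
\end{prop}
\begin{proof}
Call the given grading the weight. Put $\pi(R)=\dim\PP(R)$ and $\gamma(R)=\dim R^+/(R^+)^2$. Passing to the graded algebra of the coradical filtration preserves $\pi$ and gives an algebra with $\gamma\ge\pi$. Passing to the graded algebra of the filtration by powers of $R^+$ preserves $\gamma$ and gives an algebra with $\pi\ge\gamma$. In both cases equality means that the result is a Nichols algebra. Both operations keep the weight.

Suppose that $R$ is not a Nichols algebra, so that $\pi(R)\ne\gamma(R)$. As long as the two numbers differ, apply the operation that preserves the larger one. At each step either they become equal or their maximum increases. So the process ends, with an algebra $R'$ such that $\pi(R')\ne\gamma(R')$ and $\gr R'=\B(U)$. The module $U$ is admissible. Proposition \ref{def}(2), applied to $R'\#\kk\Gm$, gives $R'\simeq\B(U)$. Then $\pi(R')=\gamma(R')$, a contradiction.
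\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Part (1) follows from Propositions \ref{gen} and \ref{def}(1).

Let $\sigma$ be a $2$-cocycle on $A$, and let $\sigma_0$ be its restriction to $\Gm\times\Gm$. Then $\gr(A^\sigma)=(\gr A)^{\sigma_0}\simeq\B(V^{\sigma_0})\#\kk\Gm$. Here $V^{\sigma_0}$ is $V$ with the action of $g$ on $V_h$ multiplied by $\sigma_0(g,h)\sigma_0(ghg^{-1},g)^{-1}$. Together with (1), this gives the bijection in (2). There are finitely many pairs because $|\Gm|$ and $\dim V$ are bounded. Each class in $H^2(\Gm,\kk^\times)$ is represented by a cocycle with values in the $|\Gm|$-th roots of unity. So Lemma \ref{transfer} shows that the set of classes does not depend on $\kk$.
\end{proof}

\section{The isomorphism classes up to dimension $128$}\label{small}

In this section $\Gm$ is a $2$-group and $\Gm'$ is the subgroup generated by $\supp V$. Call $V$ \emph{small} if $\Gm'$ is abelian and each component of $V$ over $\Gm'$ is one of the following. Here $q\ne1$ has order $N$, and the triples stand for $(q_{11},q_{12}q_{21},q_{22})$.
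$$\begin{array}{|l|l|l|l|}\hline
&\text{braiding}&\text{minimal relations}&\text{dimension}\\\hline
\text{(i)}&q&x^N&N\\\hline
\text{(ii)}&(-1,q,-1)&x^2,\ y^2,\ (xy)^N+q_{12}^N(yx)^N&4N\\\hline
\text{(iii)}&(q,q^{-1},-1),\ N\ge4&x^N,\ y^2,\ (\ad x)^2y&4N\\\hline
\end{array}$$
The algebra (ii) is computed in \cite[\S2]{G}, and (iii) is a reflection of it. The relations of (iii) are verified in the proof of Lemma \ref{degrees}.

\begin{lem}\label{issmall}
An admissible $V$ is small if $\dim\B(V)\le32$ or $|\Gm|\le2$.
\end{lem}
\begin{proof}
The case $|\Gm|\le2$ is clear. Let $\dim\B(V)\le32$. The non abelian examples have dimension at least $64$, so $\Gm'$ is abelian. A component of rank $\ge3$ has at least six positive roots, so it does not occur.

A component of rank two with three positive roots has $m_{12}=m_{21}=1$. It is then (ii), (iii), or of Cartan type $A_2$ with dimension $N^3\ge64$. If there are four or more positive roots, no iterated reflection is of type (ii). So of any two consecutive roots one has a twist of order $\ge4$, and the dimension is at least $64$.
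\end{proof}

From now on $V$ is small. Multidegrees refer to its decomposition into lines over $\Gm'$.

\begin{lem}\label{degrees}
No degree of $\Tor_3(V)$ is a sum of two or more degrees of $\Tor_2(V)$.
\end{lem}
\begin{proof}
For each component we find a homomorphism $w$ on its lattice of degrees that vanishes on the degrees of $\Tor_2$ and on no degree of $\Tor_1$ or $\Tor_3$.

In (i) and (ii) the Nichols algebra is the quotient of a Koszul algebra, $\kk[x]$ or $\kk\langle x,y\rangle/(x^2,y^2)$, by a regular normal element of even degree. So we can take the total degree modulo $2$.

In (iii) it is $K\#\kk[x]/(x^N)$, where $K$ is a quantum exterior algebra on $y$ and $(\ad x)y$. The space $\Tor_j^K(\kk,\kk)$ has one line in each degree $(s,j)$, $0\le s\le j$. For $j\le3$, the string starting at $(0,j)$ has length $j+1$ by \eqref{string}. So this space is the module $\kk[x]/(x^{j+1})$. By the Hochschild--Serre spectral sequence, $\Tor_2$ has at most one line in each of the degrees $(N,0)$, $(2,1)$, $(0,2)$, and nothing else. The degrees of $\Tor_3$ are among $(N+1,0)$, $(N,1)$, $(3,2)$, $(0,3)$. Take $w(a,b)=a+2b$ modulo $4$.

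By the K\"unneth formula, the remaining degrees of $\Tor_2(V)$ are the $\al_i+\al_j$ with $i,j$ in different components. A degree of $\Tor_3(V)$ within one component is excluded by $w$. A sum of three simple roots has total degree $3<4$, so it is excluded too. The only other degrees are $\nu+\al_j$, with $\nu$ a degree of $\Tor_2$ of a component not containing $j$. Writing $\nu+\al_j$ as a sum would use exactly one term $\al_i+\al_j$, and would give $w(\al_i)=0$.
\end{proof}

Let $H=\B(V)\#\kk\Gm$. We consider normalized bilinear forms $\sigma=\varepsilon\otimes\varepsilon+\sum_{d\ge2}\sigma_d$ on $H$, with $\sigma_d$ supported in total degree $d$. Recall that the Hochschild cohomology $H^a(H,\kk)$ is $(\Tor_a(V)^*)^\Gm$.

\begin{lem}\label{unob}
If $\sigma$ satisfies the multiplicative $2$-cocycle identity in degrees $<d$, then it agrees in those degrees with a multiplicative $2$-cocycle.
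\end{lem}
\begin{proof}
The failure of the identity in degree $d$ is a Hochschild $3$-cocycle. Its class is invariant under gauge transformations of $\sigma$. If the class is zero, we can correct $\sigma_d$ and go on to the next degree. Restriction to $\B(V)\#\kk\Gm'$ is injective on $H^3$, so we may compute the class there.

Let $\Sigma$ be the monoid generated by the degrees of $\Tor_2(V)$. Among the components of $\sigma$ of total degree $<d$ with multidegree outside $\Sigma$, take one of least total degree. It is a Hochschild cocycle, hence a coboundary, and a gauge transformation removes it. Repeating this, we may assume that all the components of total degree $<d$ have multidegree in $\Sigma$. The class then lives in degrees that are sums of two nonzero elements of $\Sigma$. It vanishes by Lemma \ref{degrees}.
\end{proof}

Let $M\subset T(V)$ be spanned by the relations in the table and by the braided commutators between different components. Then $M\simeq\Tor_2(V)$. Two lines in a decomposition of $V$ are isomorphic only if both are components of type (i) with $q=-1$. Moreover $M\cap V^{\otimes2}=\ker(\id+c)$. It follows that $M$ is stable under $\Aut(\Gm,V)$, and in particular under $\Gm$.

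Let $A$ be a lifting, with a chosen isomorphism $\gr A\simeq H$. Since $g$ has no fixed vectors in $V_g$, the line $\kk(1-g)$ has a unique complement in $\PP_{g,1}(A)$ that is stable under conjugation by $g$. This gives a canonical surjection $T(V)\#\kk\Gm\to A$, with kernel $I_A$. The isomorphism classes of liftings are therefore the orbits of $\Aut(\Gm,V)$ on the set of ideals $I_A$.

We attach to $I_A$ a linear form $\lambda$ on $M$. Let $r$ be one of the spanning relations, of degree $g\in\Gm$.
\begin{itemize}
\item All these relations except the last one in (ii) are primitive. For them, $r=u_r$ in $A$ with $u_r\in\kk(1-g)$. There is no term in $V$, by Lemma \ref{twist} for the powers and by Lemma \ref{sign} for the others.
\item For the last relation in (ii), filter the Hopf subalgebra generated by $x,y,\Gm'$ by the length of words. By Proposition \ref{gen}, the associated graded algebra is $\B(\kk x+\kk y)\#\kk\Gm'$. So $r=u_r$ in $A$, for a unique combination $u_r$ of elements $vh$, where $h\in\Gm'$ and $v$ is an alternating word in $x,y$ of length $<2N$.
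\end{itemize}
By dimension, the elements $r-u_r$ generate $I_A$. Let $\lambda(r)$ be the coefficient of $1$ in $u_r$ if $g\ne1$, and put $\lambda(r)=0$ if $g=1$. The construction commutes with $\Aut(\Gm,V)$. Conjugation by $\Gm$ preserves $I_A$, so $\lambda\in\Lambda(V)$.

\begin{thm}\label{iso}
If $V$ is small, then $I_A\mapsto\lambda$ is a bijection onto $\Lambda(V)$. Thus the isomorphism classes of liftings of $H$ are the orbits of the linear action of $\Aut(\Gm,V)$ on $\Lambda(V)$.
\end{thm}
\begin{proof}
Suppose that $A$ and $A'$ give the same $\lambda$. Then $u_r=u'_r$ for the primitive relations. Let $r$ be the last relation in (ii). Let $F$ be the quotient of $\kk\langle x,y\rangle\#\kk\Gm'$ by the two lifted quadratic relations. This Hopf algebra maps to $A$ and to $A'$, and both maps are injective on the part $F_{<2N}$ of length $<2N$. The element
$$\Delta(r-u_r)-(r-u_r)\otimes1-g\otimes(r-u_r)$$
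lies in $F_{<2N}\otimes F_{<2N}$ and vanishes in $A\otimes A$, so it is zero. The same holds for $u'_r$. Hence $u_r-u'_r$ is $(g,1)$-primitive. It commutes with $g$, because $r$ does, so it lies in $\kk(1-g)$. Comparing the coefficients of $1$ gives $u_r=u'_r$. Thus $I_A=I_{A'}$.

For surjectivity we adjust $\lambda$ one degree at a time, starting from $H$. Let $\sigma$ be a multiplicative cocycle as above, and let $\tau$ be a normalized Hochschild $2$-cocycle of degree $d\ge2$. By Lemma \ref{unob}, there is a multiplicative cocycle $\sigma'$ that agrees with $\sigma+\tau$ in degrees $\le d$. The products of $H^\sigma$ and $H^{\sigma'}$ agree in total degree $<d$. On elements $a,b\in\B(V)$ of total degree $d$ and group degrees $g,h$, they differ by $\tau(a,b)(1-gh)$.

So $\lambda$ does not change in degrees $<d$. On the relations of degree $d$ and group degree $\ne1$, it changes by the class of $\tau$ in $H^2(H,\kk)=(M^*)^\Gm$. This class is arbitrary, so every element of $\Lambda(V)$ is reached.
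\end{proof}

Theorem \ref{main}(3) now follows from part (1), Lemma \ref{issmall} and Theorem \ref{iso}.

\begin{rem}\label{d4}
For the dihedral group of order $8$, three liftings of the module $Y_7^3$ are listed in \cite{G}. There conjugation by a reflection exchanges the relations $a^2=\lambda_1(r^2-1)$ and $b^2=\lambda_2(r^2-1)$, so $\lambda_1=\lambda_2$. Accordingly $\Lambda(Y_7^3)$ is a line and there are two liftings. This group thus carries six algebras of dimension $32$ rather than seven.
\end{rem}

\section{The number of parameters}\label{par}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $H=\B(V)\#\kk\Gm$ have dimension $2^n$. Apply (R4) to $V$. Apply it again to each $V_\beta$ that is not a line, over the group generated by its support, and so on. In this way $\B(V)$ is built by smash products from $s$ truncated polynomial algebras, and $s\le n-1$. By the Hochschild--Serre spectral sequence, $\sum_a\dim\Tor_a(V)\,t^a$ is bounded coefficientwise by $(1-t)^{-s}$. Hence $\dim H^2(H,\kk)\le\binom n2$.

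Decompose the normalized Hochschild $2$-cochains as a graded direct sum $B\oplus Z\oplus C$, where $B$ is the space of coboundaries and $B\oplus Z$ the space of cocycles. Let $\sigma$ be as in Proposition \ref{def}(1). Gauge transformations, applied degree by degree, bring $\sigma-\varepsilon\otimes\varepsilon$ into $Z\oplus C$. The cocycle identity then determines the component in $C$ recursively from the component in $Z$. So these cocycles form a variety of dimension at most $\binom n2$. By part (1), finitely many such varieties meet all the isomorphism classes in dimension $2^n$. Isomorphism is a constructible relation, and the upper bound follows.

For the lower bound put $r=\lceil\log_2n\rceil+2$, and let $\Gm=\langle g\rangle$ have order $2^r$. The elements $g_i=g^{4i+1}$, $1\le i\le n-r$, are distinct, and $g_ig_j\ne1$ for all $i,j$. By Theorem \ref{iso}, each symmetric matrix $(\lambda_{ij})$ defines a Hopf algebra of dimension $2^n$. It is generated by $\Gm$ and $(g_i,1)$-primitive elements $a_i$, with
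$$ga_i=-a_ig,\qquad a_ia_j+a_ja_i=\lambda_{ij}(1-g_ig_j).$$
The torus that rescales the $a_i$ has finite index in $\Aut(\Gm,V)$. So each orbit contains only finitely many matrices with all $\lambda_{ii}=1$. These matrices form a family of dimension $\binom{n-r}2$.
\end{proof}

\begin{thebibliography}{AHV}
\bibitem[AHS]{AHS} N. Andruskiewitsch, I. Heckenberger \& H.-J. Schneider, \emph{The Nichols algebra of a semisimple Yetter--Drinfeld module}, Amer. J. Math. \textbf{132} (2010).
\bibitem[AHV]{AHV} N. Andruskiewitsch, I. Heckenberger \& L. Vendramin, \emph{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.
\bibitem[AS]{AS} N. Andruskiewitsch \& H.-J. Schneider, \emph{On the classification of finite-dimensional pointed Hopf algebras}, Ann. of Math. \textbf{171} (2010).
\bibitem[A]{A} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. \textbf{683} (2013).
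\bibitem[AG]{AG} I. Angiono \& A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations}, Selecta Math. \textbf{25} (2019).
\bibitem[AKM]{AKM} I. Angiono, M. Kochetov \& M. Mastnak, \emph{On rigidity of Nichols algebras}, J. Pure Appl. Algebra \textbf{219} (2015).
\bibitem[ALS]{ALS} I. Angiono, S. Lentner \& G. Sanmarco, \emph{Pointed Hopf algebras over non-abelian groups with non-simple standard braidings}, arXiv:2206.10726.
\bibitem[BLS]{BLS} A. Barvels, S. Lentner \& C. Schweigert, \emph{Partially dualized Hopf algebras have equivalent Yetter--Drinfel'd modules}, J. Algebra \textbf{430} (2015).
\bibitem[GS]{GS} M. Gerstenhaber \& S. D. Schack, \emph{Bialgebra cohomology, deformations, and quantum groups}, Proc. Nat. Acad. Sci. USA \textbf{87} (1990).
\bibitem[G]{G} M. Gra\~na, \emph{Pointed Hopf algebras of dimension $32$}, Comm. Algebra \textbf{28} (2000); arXiv:math/0110033.
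\bibitem[H]{H} I. Heckenberger, \emph{Classification of arithmetic root systems}, Adv. Math. \textbf{220} (2009).
\bibitem[HS]{HS} I. Heckenberger \& H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. \textbf{247}, AMS, 2020.
\bibitem[HV1]{HV1} I. Heckenberger \& L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. \textbf{19} (2017).
\bibitem[HV2]{HV2} I. Heckenberger \& L. Vendramin, \emph{The classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. \textbf{19} (2017).
\bibitem[Ma]{Ma} A. Masuoka, \emph{Defending the negated Kaplansky conjecture}, Proc. Amer. Math. Soc. \textbf{129} (2001).
\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, arXiv:1907.11490.
\bibitem[T]{T} R. Taillefer, \emph{Cohomology theories of Hopf bimodules and cup-product}, Algebr. Represent. Theory \textbf{7} (2004).
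\bibitem[X]{X} R. Xiong, \emph{Pre-Nichols algebras and generation of pointed Hopf algebras in positive characteristic}, arXiv:2610.25242.
\bibitem[Pr]{Z} \emph{On the Andruskiewitsch--Schneider conjecture}, preprint, arXiv:2612.22198.
\end{thebibliography}
\end{document}
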